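# Pluriclosed flow and steady solitons on non-Kähler toric manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the pluriclosed flow on a compact complex manifold with a maximal torus action. For invariant metrics of real type, we show that a system of linear equations decides whether a steady soliton exists, and that the flow converges to a soliton whenever this system has a positive solution. As a consequence, in each complex dimension $n\ge3$ there are infinitely many topological types of simply connected non-Kähler manifolds carrying a pluriclosed metric with vanishing Bismut–Ricci form.

## 0. Introduction

Let $M$ be a compact complex manifold of dimension $n$ on which a compact torus $K$ acts holomorphically and maximally, in the sense of Ishida [Is]. Toric manifolds, diagonal Hopf surfaces and complex moment-angle manifolds are examples.

A Hermitian metric $g$ with fundamental form $\omega$ is *pluriclosed* if $\partial\bar\partial\omega=0$. Write $\mathrm{Ric}^B$ for the Ricci form of its Bismut connection. The *pluriclosed flow* of Streets and Tian [ST] is
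$$\partial_t\omega=-(\mathrm{Ric}^B)^{1,1}.$$
A pluriclosed metric is a *steady soliton* if $(\mathrm{Ric}^B)^{1,1}=L_X\omega$ for a real holomorphic vector field $X$. It is *Bismut–Hermitian–Einstein* if $\mathrm{Ric}^B=0$. The latter are the non-Kähler counterparts of Calabi–Yau metrics.

Let $D_1,\dots,D_N$ be the invariant divisors of $M$, and let $\xi_1,\dots,\xi_N$ be the corresponding ray generators of its fan. In Section 1 we define invariant pluriclosed metrics *of real type*. They exist as soon as $M$ has any pluriclosed metric. Each of them determines a symmetric $N\times N$ matrix $(A_{ij})$ with nonnegative entries, which is constant along the flow. We shall prove

**Main Theorem.** *Let $g$ be a pluriclosed metric of real type on $M$, with matrix $(A_{ij})$. Suppose that there are numbers $v_1,\dots,v_N>0$ with*
$$\sum_jA_{ij}v_j=1,\qquad i=1,\dots,N.\tag{0.1}$$
*Then the pluriclosed flow starting at $g$ exists for all time. After pull-back by a one-parameter group of automorphisms, it converges smoothly to a steady soliton of real type with the same matrix. The limit is Bismut–Hermitian–Einstein if and only if $\sum_jv_j\xi_j=0$.*

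*Conversely, the matrix of any steady soliton of real type admits a positive solution of (0.1).*

**Corollary.** *For all $n\ge3$ and $r\ge0$ there is a compact simply connected non-Kähler complex $n$-fold with $b_2=r$ which admits a Bismut–Hermitian–Einstein metric. If $r\ge1$, it admits no Bismut-flat metric and is not biholomorphic to a product. If $n=3$, it is diffeomorphic to $r(S^2\times S^4)\,\#\,(r+1)(S^3\times S^3)$.*

The existence problem for these metrics is understood on surfaces. Streets [St] constructed solitons on Hopf surfaces. Streets and Ustinovskiy [SU] recovered them by toric methods and proved convergence of the flow for a class of cohomogeneity one initial data. Zhang and Zhou [ZZ] completed the classification.

In higher dimensions, Garcia-Fernandez, Jordan and Streets [GJS] proved convergence of the flow when a Bismut-flat metric is given in advance, and they pointed out the lack of other non-Kähler Bismut–Hermitian–Einstein metrics. On threefolds the equation reduces to a sixth order PDE [ABLS]. Apostolov, Lahdili and Lee [ALL], extending [CGMS], found explicit non-flat solutions on $S^3\times S^3$ and $S^1\times S^2\times S^3$. Barbaro [Ba] recently produced pluriclosed deformations of Bismut-flat manifolds, with a view to finding solutions in all dimensions. The six-manifolds in the Corollary were shown in [GGP] to admit pluriclosed metrics and, separately, Hermitian metrics with $\mathrm{Ric}^B=0$. To our knowledge, no general existence theorem was available beyond surfaces, and it was not known whether infinitely many simply connected topological types occur in a fixed dimension.

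Our plan comes from Zhu's proof [Zh], by the Kähler–Ricci flow, of the Wang–Zhu theorem [WZ]. One passes to a real flow, recenters it by translations in the complexified torus, and shows that the recentered potential stays at bounded distance from its piecewise linear asymptotic cone. A soliton then appears in the limit, without its existence being assumed.

A pluriclosed metric has no scalar potential, so we replace Zhu's convex function by a spacelike submanifold of a pseudo-Euclidean space. The flow becomes mean curvature flow, and solitons become translators. Perelman's estimate and the minimal ellipsoid are replaced by a maximum principle for the pseudo-distance, a function used by Cheng–Yau [CY] and Ecker [Ec]; see also [LL]. Null polygons as asymptotic data are familiar from the theory of maximal surfaces [LTW]. The evolution of the Gauss map is a version of results in [Wa] and [GJS], and the Calabi type identity in Section 4 is that of [JS] and [GJS].

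The paper is arranged as follows. Section 1 introduces the potentials, and Section 2 reduces the flow to a real one. Section 3 contains the $C^0$-estimate and Section 4 the higher order estimates. The Main Theorem is proved in Section 5 and the Corollary in Section 6.

## 1. Potentials of invariant pluriclosed metrics

In this section we attach a spacelike submanifold to an invariant pluriclosed metric.

We first recall the structure of $M$ from [Is]. There is an open dense orbit $M^\circ=\mathbb C^n/\Lambda$, where $\Lambda$ is a lattice in a real subspace $\mathfrak k$, and $K=\mathfrak k/\Lambda$. In suitable linear coordinates $(w,\zeta)\in\mathbb C^d\times\mathbb C^k$ we have $\mathfrak k=\{\operatorname{Re}w=0\}$. We exclude complex tori, so $d\ge1$. Invariant functions on $M^\circ$ are functions of $x=2\operatorname{Re}w\in\mathbb R^d$. On them $\partial/\partial w_a=\partial/\partial x_a=:\partial_a$.

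The complement of $M^\circ$ is $\bigcup D_i$. The divisor $D_i$ is fixed by the circle generated by
$$\nu_i=2\pi\sqrt{-1}\,(-\xi_i,\phi_i)\in\Lambda,\qquad \xi_i\in\mathbb R^d,\quad\phi_i\in\mathbb C^k.$$
The $\xi_i$ generate the rays of a complete simplicial fan. For each maximal cone $\sigma$, the $\nu_i$ with $i\in\sigma$ are part of a basis of $\Lambda$. Conversely, any such data define a manifold $M$.

For each $\sigma$ there are *adapted coordinates*, with $w$ indexed by $\sigma$, in which $\xi_i=-\varepsilon_i$ and $\phi_i=0$ for $i\in\sigma$. Here $\varepsilon_i$ is the standard basis. Then $z_i=e^{w_i}$ and $\zeta$ are local coordinates on an open set $M_\sigma$, and $D_i=\{z_i=0\}$. The compact sets $\{|z_i|\le1\}\subset M_\sigma$ cover $M$.

Put $\rho_i=|z_i|^2=e^{x_i}$, and let $\mathcal S$ stand for any smooth function of $\rho\in[0,\infty)^d$. By Whitney's theorem on even functions, an invariant Hermitian form is smooth on $M_\sigma$ exactly when its components in the coordinates $(w,\zeta)$ satisfy
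$$g_{a\bar b}=\delta_{ab}\rho_a\mathcal S+\rho_a\rho_b\mathcal S,\qquad g_{a\bar\mu}=\rho_a\mathcal S,\qquad g_{\mu\bar\nu}=\mathcal S.\tag{1.1}$$
Latin indices refer to $w$ and Greek indices to $\zeta$.

For an invariant metric, $\partial\bar\partial\omega=0$ means that $\partial_a\partial_bg_{\mu\bar\nu}=0$, that $\partial_b(\partial_ag_{c\bar\mu}-\partial_cg_{a\bar\mu})=0$, and that
$$\partial_a\partial_bg_{c\bar l}-\partial_c\partial_bg_{a\bar l}-\partial_a\partial_lg_{c\bar b}+\partial_c\partial_lg_{a\bar b}=0.\tag{1.2}$$
The functions $g_{\mu\bar\nu}$ are affine and bounded, hence constant. We normalize them to be $\delta_{\mu\nu}$. The constants $\partial_ag_{c\bar\mu}-\partial_cg_{a\bar\mu}$ vanish by (1.1). So $g_{a\bar\mu}=\partial_af_\mu$ for a map $f:\mathbb R^d\to\mathbb C^k$, and
$$g=h_{a\bar b}\,dw_a\,d\bar w_b+\sum_\mu|d\zeta_\mu+\partial f_\mu|^2,\qquad h_{a\bar b}=g_{a\bar b}-f_a\cdot\bar f_b.\tag{1.3}$$
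Here $f_a=\partial_af$. We say that $g$ is **of real type** if the matrix $h$ is real. This is automatic when $d=1$.

Equation (1.2) has real coefficients. It is satisfied by every exact two-form on $\mathbb R^d$, in particular by $\operatorname{Im}(f_a\cdot\bar f_b)$, and therefore by $\operatorname{Im}h$. So replacing $h$ by $\bar h$ or $\operatorname{Re}h$ in (1.3) gives another smooth pluriclosed metric on $M$. Averaging over $K$ first, we see that any pluriclosed metric produces one of real type.

Let $g$ be of real type. Equation (1.2) for $\operatorname{Re}g_{a\bar b}$ is the Saint-Venant condition. Hence $\operatorname{Re}g_{a\bar b}=\partial_ay_b+\partial_by_a$ for some $y:\mathbb R^d\to\mathbb R^d$. Give $W=\mathb{R}^d\times\mathbb R^d\times\mathbb C^k$ the quadratic form
$$\langle(x,y,f),(x,y,f)\rangle=2x\cdot y-|f|^2,$$
which has signature $(d,d+2k)$. The map $F(x)=(x,y(x),f(x))$ satisfies
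$$h_{ab}=\langle F_a,F_b\rangle.$$
We call $F$ a **potential** of $g$. Conversely, every such spacelike graph defines a pluriclosed metric on $M^\circ$ by (1.3). Integrating along a segment and using the Cauchy–Schwarz inequality for $f$, we get
$$\langle F(x)-F(x'),F(x)-F(x')\rangle\ge0.\tag{1.4}$$

The potential is unique up to constants and a change $y\mapsto y+Cx$ with $C$ skew, which is an isometry of $W$. A change of coordinates $(w,\zeta)\mapsto(Pw,\zeta+Bw)$ replaces $(x,f)$ by $(Px,f-Bx)$, and this also extends to a linear isometry of $W$. We regard all these isometries as changes of frame.

**Lemma 1.1.** *There are vectors $e_i=(\xi_i,*,\phi_i)\in W$ and numbers $\ell_i$ with the following property. For each $\sigma$, in adapted coordinates and after a skew change of $y$,*
$$e_i=(-\varepsilon_i,0,0),\qquad y_i=-\ell_i+\rho_im_i\quad(i\in\sigma),\tag{1.5}$$
*where $m_i>0$ and $f$ are smooth functions of $\rho$.*

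*Proof.* The assertion on $f$ follows from (1.1). Put $s_{ab}=\operatorname{Re}g_{a\bar b}$ and $\gamma_{ab}=\partial_ay_b-\partial_by_a$. Then $\partial_c\gamma_{ab}=\partial_as_{bc}-\partial_bs_{ac}$. By (1.1), for $a\ne b$ this equals $\rho_a\rho_b\mathcal S$ if $c\in\{a,b\}$, and $\rho_a\rho_b\rho_c\mathcal S$ otherwise. Hence $\gamma_{ab}=\mathrm{const}+\rho_a\rho_b\mathcal S$.

A skew change of $y$ removes the constant. Then $\partial_ay_b=\delta_{ab}\rho_b\mathcal S+\rho_a\rho_b\mathcal S$, so $y_b=\mathrm{const}+\rho_bm_b$ with $m_b$ smooth. We have $2\partial_by_b\ge h_{bb}$, and $h_{bb}/\rho_b$ is positive on all of $M_\sigma$. So $m_b>0$.

Finally, $e_i=\lim_{s\to\infty}F(x+s\xi_i)/s$ and $\ell_i=\lim_{s\to\infty}\langle e_i,F(x+s\xi_i)\rangle$ do not depend on $\sigma\ni i$. ∎

We call the frame in Lemma 1.1 *adapted* to $\sigma$. Define
$$A_{ij}=-2\langle e_i,e_j\rangle,\qquad u_i(q)=\ell_i-\langle e_i,q\rangle\quad(q\in W).$$
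Then $A_{ij}=0$ when $i$ and $j$ lie in a common cone, and $u_i(F)=\rho_im_i>0$ on $\mathbb R^d$. Letting $x$ tend to infinity in the direction $\xi_j$, we see that $A_{ij}\ge0$.

Let $\kappa:\mathbb R^d\to W$ be the map which is linear on each cone and has $\kappa(\xi_i)=e_i$. By (1.5), $F-\kappa$ is bounded. Thus the image of $\kappa$ is the asymptotic cone of $F$.

**Lemma 1.2.** *For each $\sigma$ there is $q_\sigma\in W$ with $u_i(q_\sigma)=0$ for $i\in\sigma$ and $u_j(q_\sigma)>0$ for $j\notin\sigma$.*

*Proof.* In the adapted frame put $q^0=(0,(-\ell_i)_{i\in\sigma},f|_{\rho=0})$, and let $q_\sigma=q^0+s\sum_{i\in\sigma}e_i$ with $s$ large. The only indices to check are those $j\notin\sigma$ with $A_{ij}=0$ for all $i\in\sigma$.

For such $j$, the null vector $e_j$ has zero $y$-component, hence zero $f$-component. So $e_j=\sum_{l\in\sigma}c_le_l$. Some $c_i$ is negative, because $\xi_j$ is not in the cone $\sigma$. We have
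$$0<u_j(F)=u_j(q^0)+\sum_lc_lu_l(F).$$
Keep $\rho_i=1$ and let the other $\rho_l$ tend to $0$. This gives $u_j(q_\sigma)=u_j(q^0)>0$. ∎

## 2. Reduction to a real flow

In this section we show that the pluriclosed flow is the mean curvature flow of the potential, and we prove the converse part of the Main Theorem.

In holomorphic coordinates put
$$\beta_i=g^{r\bar s}\partial_rg_{i\bar s}-\tfrac12\partial_i\log\det g.$$
The $(1,0)$-form $\beta$ is the sum of $\frac12\partial\log\det g$ and a global smooth form, a trace of the torsion. The standard formulas for the Bismut–Ricci form and the flow (see [ST], [SU]) are
$$\mathrm{Ric}^B=\sqrt{-1}\,d(\beta-\bar\beta),\qquad\partial_tg_{i\bar j}=\partial_{\bar j}\beta_i+\partial_i\overline{\beta_j}.\tag{2.1}$$

For a metric (1.3), the Chern Laplacian $\Delta=g^{r\bar s}\partial_r\partial_{\bar s}$ acts on invariant functions as the real operator $L=h^{a\bar b}\partial_a\partial_b$. Also $\det g=\det h$. Using the frame $\partial_{w_a}-f_a\cdot\partial_\zeta$, $\partial_{\zeta_\mu}$, we find
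$$\beta_\mu=L\bar f_\mu,\qquad\beta_c=\beta_c^h+f_c\cdot L\bar f,\qquad\beta_c^h:=h^{a\bar b}\partial_ah_{c\bar b}-\tfrac12\partial_c\log\det h.$$
If $g$ is of real type, then $\beta_c^h$ is a trace of the Christoffel symbols of $h$, so $\beta_c^h=\langle LF,F_c\rangle$. Therefore
$$\beta_c=Ly_c+\sqrt{-1}\operatorname{Im}(f_c\cdot L\bar f).\tag{2.2}$$
In adapted coordinates $\det g$ is $\prod\rho_i$ times a smooth positive function. So in an adapted frame
$$Ly_c=\tfrac12+\rho_c\mathcal S,\qquad Lf=\mathcal S.\tag{2.3}$$

**Proposition 2.1.** *The pluriclosed flow preserves metrics of real type. Its potentials can be chosen to satisfy $\partial_tF=LF$. Then the $e_i$ are constant, and $\ell_i(t)=\ell_i-t/2$.*

*Proof.* By uniqueness of the flow [ST], $g(t)$ is $K$-invariant. By (2.1), $g_{\mu\bar\nu}$ is constant in time, and the flow is equivalent to
$$\partial_tf=Lf,\qquad\partial_th_{a\bar b}=\partial_b\beta_a^h+\partial_a\overline{\beta_b^h}+2\operatorname{Re}(f_{ab}\cdot L\bar f).$$
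This system is unchanged when $h$ is replaced by $\bar h$. So $(\bar h,f)$ defines a smooth solution on $M$ with the same initial value. By uniqueness, $h=\bar h$.

Define $y(t)$ by $\partial_ty_c=\operatorname{Re}\beta_c$. By (2.1), $F(t)$ is a potential of $g(t)$, and by (2.2), $\partial_tF=LF$. The last assertion follows by integrating (2.3) in time. ∎

For $v\in W$, let $\bar v\in\mathbb R^d$ be its $x$-component, and put
$$\mathcal L=L+\bar v\cdot\partial_x,\qquad\Box=\partial_t-\mathcal L.$$
The field $X=\bar v\cdot\partial_x$ generates translations of $w$, so it is a real holomorphic vector field on $M$. Thus $\mathcal L$ is the restriction to invariant functions of the elliptic operator $\Delta+X$ on $M$.

**Proposition 2.2.** *A metric of real type is a steady soliton if and only if $\mathcal LF=v$ for some $v\in W$. In that case $v=\sum v_ie_i$ for a positive solution $(v_i)$ of (0.1). The metric is Bismut–Hermitian–Einstein if and only if $\mathcal LF=v$ holds with $\bar v=0$.*

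*Proof.* If $\mathcal LF=v$, then $F(x-t\bar v)+tv$ solves $\partial_tF=LF$, so $g$ is a soliton. If moreover $\bar v=0$, then $Ly$ and $Lf$ are constant. By (2.2), $\beta-\bar\beta$ is then closed, so $\mathrm{Ric}^B=0$.

Conversely, suppose $(\mathrm{Ric}^B)^{1,1}=L_X\omega$. After averaging over $K$, the field $X$ is constant on $M^\circ$. Discarding its component in $\mathfrak k$, we may take $X=\bar v\cdot\partial_x$. When $\mathrm{Ric}^B=0$ we take $X=0$.

The soliton equation says that the $f$-component of $\mathcal LF$ is constant, and that its $y$-component has zero symmetric gradient. So $\mathcal LF$ is affine. It is bounded by (1.5) and (2.3), hence equal to a constant $v$. Restricting (2.3) to $D_i$ gives $\langle v,e_i\rangle=-\frac12$.

On $M_\sigma$, the function $F+\sum_{i\in\sigma}e_i\log|z_i|^2$ is smooth. By the Poincaré–Lelong formula,
$$(\Delta+X)F=v-\sum_ie_i\mu_i$$
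as distributions on $M$, where $\mu_i$ is a nonzero positive measure on $D_i$. The adjoint of $\Delta+X$ has a smooth positive density in its kernel. Pairing with this density gives $v=\sum v_ie_i$ with all $v_i>0$. Now $\langle v,e_i\rangle=-\frac12$ is (0.1). ∎

For a spacelike graph $p:\mathbb R^d\to W$, write $\eta=\eta^\top+\eta^\perp$ for the splitting of a vector into tangent and normal parts. Put
$$R\eta=\eta^\top-\eta^\perp,\qquad G(\eta,\eta')=\langle R\eta,\eta'\rangle.$$
The form $G$ is positive definite, and
$$G(\eta,\eta')=2h^{ab}\,\partial_a\langle\eta,p\rangle\,\partial_b\langle\eta',p\rangle-\langle\eta,\eta'\rangle\tag{2.4}$$
for constant vectors $\eta,\eta'$.

**Lemma 2.3.** *Let $v\in W$ and suppose that $\Box p=-v$, where $h$ is the metric induced by $p$.*

*(a) We have $\Box G=-h^{ab}G_aG^{-1}G_b$. In particular, $\Box\log G(\eta,\eta)\le0$ for every constant $\eta\ne0$.*

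*(b) If $Y$ is the variation field of a smooth family of such solutions and $J=Y^\perp$, then*
$$\Box\,G(J,J)=-2h^{ab}G(J_a,J_b).$$

*Proof.* Let $\mathrm{II}_{ab}=p_{ab}^\perp$. The endomorphism $R_a=\partial_aR$ interchanges the tangent and normal spaces, and $R_ap_b=2\mathrm{II}_{ab}$.

Apply $\Box$ to $Rp_c=p_c$ and use $\Box p_c=(\partial_ch^{ab})p_{ab}$. We get
$$((\Box R)p_c)^\perp=2(\partial_ch^{ab})\mathrm{II}_{ab}+4h^{ab}\Gamma^l_{bc}\mathrm{II}_{al}=0.$$
Since $\Box R$ is self-adjoint, it commutes with $R$. Applying $\Box$ to $R^2=1$ now gives $\Box R=Rh^{ab}R_aR_b$. This is the equation in (a). The inequality follows from it by the Cauchy–Schwarz inequality.

For (b), we have $\Box Y=-2h^{ac}h^{bl}\langle Y_c,p_l\rangle p_{ab}$ and
$$\Box J=(\Box Y)^\perp+h^{ab}R_aY_b-\tfrac12(\Box R)Y.$$
The normal parts of the first two terms cancel. Since $R_aJ=-2J_a^\top$, we obtain $\langle\Box J,J\rangle=2h^{ab}\langle J_a^\top,J_b^\top\rangle$. Substitute this into
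$$\Box\langle J,J\rangle=2\langle\Box J,J\rangle-2h^{ab}\langle J_a,J_b\rangle$$
and use $G(J,J)=-\langle J,J\rangle$. ∎

## 3. The $C^0$-estimate

In this section we show that the recentered potential stays near its asymptotic cone.

From now until the end of Section 5, we assume that (0.1) has a positive solution. Put $v=\sum v_ie_i$, so that $\langle v,e_i\rangle=-\frac12$. Let $F$ be the solution in Proposition 2.1 on its maximal time interval, and set
$$p(x,t)=F(x+t\bar v,t)-tv.$$
Then $\Box p=-v$. The map $p(\cdot,t)$ is a potential of the pull-back of $g(t)$ by the flow of $X$. Its data $e_i,\ell_i$ do not depend on $t$.

Constants $C,c>0$ below are independent of time. They are also uniform over any $C^\infty$-compact family of initial potentials with the same $e_i,\ell_i$. We fix a Euclidean norm $|\cdot|$ on $W$.

**Lemma 3.1.** *The space $W_0=\operatorname{span}\{e_i\}$ is nondegenerate, and*
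$$\langle v,p\rangle\le C-c|p|.\tag{3.1}$$

*Proof.* Let $\eta\in W_0\cap W_0^\perp$, and let $\eta'=\kappa(\bar\eta)$, where $\bar\eta$ is the $x$-component of $\eta$. The vector $\eta-\eta'$ is null and has zero $x$-component, so it has the form $(0,y,0)$. For every $j$,
$$y\cdot\xi_j=-\langle\eta',e_j\rangle\ge0.$$
The fan is complete, so $y=0$. Thus $\eta=\sum s_ie_i$ with all $s_i\ge0$. Then $0=\langle v,\eta\rangle=-\frac12\sum s_i$, and $\eta=0$.

We have $\langle v,p\rangle=\sum v_i(\ell_i-u_i(p))$, with $v_i>0$ and $u_i(p)>0$. So $\langle v,p\rangle\le C-c\sum_i|\langle e_i,p\rangle|$.

For $\eta\in W_0^\perp$, the function $\langle\eta,p\rangle$ is smooth on $M$ and is annihilated by $\Box$. By the maximum principle it is uniformly bounded. Since $W=W_0\oplus W_0^\perp$, we obtain (3.1). ∎

**Lemma 3.2.** *Let $\Psi$ be smooth and bounded above on $\mathbb R^d\times[0,t_1]$. Suppose that $\Psi\le C_1$ at every point where $\Box\Psi\ge-1$. Then $\Psi\le\max\{C_1,\sup\Psi(\cdot,0)\}$.*

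*Proof.* By (3.1), the function $\Psi+\epsilon(\langle v,p\rangle-C)$ attains its maximum and is at most $\Psi$. Since $\Box\langle v,p\rangle$ is constant, a maximum at positive time has $\Box\Psi\ge-1$ when $\epsilon$ is small. Let $\epsilon\to0$. ∎

For each maximal cone $\sigma$ put
$$\Theta_\sigma=-\tfrac12\langle p-q_\sigma,p-q_\sigma\rangle.$$
By (3.1),
$$\Box\Theta_\sigma=d+\langle v,p-q_\sigma\rangle\le C-c|p|.\tag{3.2}$$
On a maximal cone $\tau$, in the coordinates adapted to $\tau$, formula (1.5) gives
$$\Theta_\sigma=-\sum_{j\in\tau\setminus\sigma}u_j(q_\sigma)|x_j|+O(1).\tag{3.3}$$
Here $O(1)$ is bounded on each compact time interval.

**Proposition 3.3.** *We have $|p(x,t)-\kappa(x)|\le C$.*

*Proof.* By (3.3) and Lemma 1.2, $\Theta_\sigma$ is bounded above on compact time intervals. Where $\Box\Theta_\sigma\ge-1$, inequality (3.2) bounds $|p|$, and hence $\Theta_\sigma$. So $\Theta_\sigma\le C$ by Lemma 3.2.

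Write $q_\sigma=(x^0,-\ell,f^0)$ in the frame adapted to $\sigma$. Then
$$\Theta_\sigma=\sum_{i\in\sigma}(x_i^0-x_i)u_i(p)+\tfrac12|f-f^0|^2.\tag{3.4}$$
So $u_i(p)$ and $f$ are bounded on the translated cone $\{x_i\le\min(x_i^0-1,0),\ i\in\sigma\}$. This proves the estimate on the union $\Omega$ of these translated cones.

There is $r_0$ such that every ball of radius $r_0$ in $\mathbb R^d$ meets $\Omega$. Given $x$, write $p(x)-\kappa(x)=(0,\hat y,\hat f)$ in a fixed frame. Choose a unit vector $\theta$ with $\theta\cdot\hat y=|\hat y|$, and choose $x'\in\Omega$ with $|x'-x-2r_0\theta|\le r_0$. Since $\kappa$ is Lipschitz,
$$p(x')-p(x)=(x'-x,\ -\hat y+O(1),\ -\hat f+O(1)),$$
now with uniform $O(1)$. Inequality (1.4) gives $2r_0|\hat y|+|\hat f+O(1)|^2\le C$. ∎

## 4. Estimates of the metric

In this section we bound the metric and all its derivatives, up to the divisors.

Fix $\sigma$ and its adapted frame. Let $e_i^*=(0,\varepsilon_i,0)$, and let $n_1,\dots,n_{2k}$ be the standard real basis of $\mathbb C^k\subset W$. Denote by $\mathbf G_\sigma$ the matrix of the Hermitian extension of $G$ in the holomorphic frame
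$$z_i^{-1}e_i,\qquad z_ie_i^*,\qquad n_\mu\tag{4.1}$$
of $W\otimes\mathbb C$. Its determinant is $1$.

This matrix extends smoothly across the divisors. Indeed, (1.5) gives $h_{ab}=2\delta_{ab}\rho_am_a+\rho_a\rho_b\mathcal S$, and hence $h^{ab}=\delta_{ab}/(2\rho_am_a)+\mathcal S$. By (2.4),
$$G(e_i,e_j)=\delta_{ij}\rho_im_i+\rho_i\rho_j\mathcal S,\qquad G(e_i^*,e_j^*)=\frac{\delta_{ij}}{\rho_im_i}+\mathcal S.$$
The entries $G(e_i,e_j^*)$ and $G(e_i,n_\mu)$ have the form $\rho_i\mathcal S$, and the remaining ones have the form $\mathcal S$.

By (1.3) and (2.4), the correspondence
$$dz_i\mapsto z_ie_i^*,\qquad d\zeta_\mu\mapsto n_{2\mu-1}+\sqrt{-1}\,n_{2\mu}\tag{4.2}$$
identifies $2g^{-1}$ with the restriction of $\mathbf G_\sigma$ to a constant subspace. Here $g$ is the metric defined by $p$.

**Proposition 4.1.** *For each $r_1>0$ there is $C$ such that $C^{-1}\le\mathbf G_\sigma\le C$ on $\{x_i\le r_1,\ i\in\sigma\}$.*

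*Proof.* The trace of $\mathbf G_\sigma$ is a sum of terms $e^{\lambda(x)}G(\eta,\eta)$. Here $\eta$ runs over the basis $\mathcal B_\sigma=\{e_i,e_i^*,n_\mu\}$, and $\lambda$ is $-x_i$, $x_i$ or $0$ respectively. By Lemma 2.3(a) and the convexity of the logarithm of a sum of exponentials,
$$\Box\log\operatorname{tr}\mathbf G_\sigma\le C.$$
Consider
$$\Psi=\log\operatorname{tr}\mathbf G_\sigma+\sum_{\eta\in\mathcal B_\sigma}\log\big(1+e^{\langle\eta,p\rangle}\big)+B\,\Theta_\sigma.$$

We first choose $B$ so that $\Psi$ is bounded above on compact time intervals. Let $\tau$ be a maximal cone and $j\in\sigma\cap\tau$. Both $\mathcal B_\sigma$ and $\mathcal B_\tau$ are compatible with the flag $\mathbb Re_j\subset e_j^\perp\subset W$. On its three graded pieces, both frames (4.1) carry the powers $z_j^{-1},1,z_j$. So the transition matrix between the frames has monomial entries with no pole along $D_j$. Also $\langle\eta,e_j\rangle\le0$ for $\eta\in\mathcal B_\sigma$.

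Since $\mathbf G_\tau$ is smooth, on the cone $\tau$ the first two terms of $\Psi$ are at most
$$C'\sum_{j\in\tau\setminus\sigma}|x_j|+O(1),$$
where $C'$ depends only on the frames. By (3.3) and Lemma 1.2, a fixed large $B$ has the required property.

Next, (3.2) gives
$$\Box\Psi\le C-c|p|-\sum_{\eta\in\mathcal B_\sigma}\frac{e^{\langle\eta,p\rangle}}{(1+e^{\langle\eta,p\rangle})^2}\,\langle\eta^\top,\eta^\top\rangle.$$
At a point where $\Box\Psi\ge-1$, this bounds first $|p|$, and then each $\langle\eta^\top,\eta^\top\rangle$. So it bounds each $G(\eta,\eta)$, and hence $\Psi$. By Lemma 3.2, $\Psi\le C$ everywhere.

On $\{x_i\le r_1\}$, Proposition 3.3 and (3.4) give $\Theta_\sigma\ge-C$. Thus $\operatorname{tr}\mathbf G_\sigma\le C$ there. The lower bound follows from $\det\mathbf G_\sigma=1$. ∎

**Proposition 4.2.** *The flow exists for all time. The recentered metrics are uniformly equivalent to a fixed metric and bounded in every $C^l(M)$. The functions $u_i(p)$, $i\in\sigma$, and $f$ are bounded in every $C^l$ on compact subsets of $M_\sigma$.*

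*Proof.* Uniform equivalence follows from Proposition 4.1 and (4.2).

Fix $t_0$. On the part of $[t_0,t_0+1]$ where the flow exists, pull it back by the fixed translation $x\mapsto x+t_0\bar v$. The result is an ordinary pluriclosed flow. On each coordinate ball in $(z,\zeta)$, its matrix $\mathbf G=\mathbf G_\sigma$ is uniformly bounded above and below.

Lemma 2.3(a) with $v=0$ says that
$$\mathbf G^{-1}\partial_t\mathbf G=g^{r\bar s}\partial_{\bar s}\Upsilon_r,\qquad\Upsilon=\mathbf G^{-1}\partial\mathbf G.\tag{4.3}$$
Here we used that this equation is invariant under holomorphic changes of frame. It extends across the divisors by continuity. Taking a trace gives $(\partial_t-\Delta)\operatorname{tr}\mathbf G\le-c|\Upsilon|^2$.

Let $\nabla$ denote the Chern connections of $g$ and $\mathbf G$, and let $T$ be the torsion of $g$. From (4.3) and the Bianchi identity,
$$\partial_t\Upsilon_i=g^{r\bar s}\big(\nabla_r\nabla_{\bar s}\Upsilon_i-T_{ir}^l\nabla_{\bar s}\Upsilon_l\big).$$
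The flow can also be written as $\partial_tg=-S+Q$ [ST], where $S$ is the second Chern–Ricci tensor and $Q_{i\bar j}=\sum T_{ir}^l\overline{T_{jr}^l}$ in a unitary frame. In the evolution of $|\Upsilon|^2$, the curvature terms from commuting derivatives cancel those from the evolution of $g$ and $\mathbf G$, and $Q$ completes a square:
$$(\partial_t-\Delta)|\Upsilon|^2=-|\nabla^{1,0}\Upsilon|^2-\sum_{r,l}\Big|\nabla_{\bar r}\Upsilon_l+\sum_i\overline{T_{ir}^l}\,\Upsilon_i\Big|^2.$$

By (4.2), $|T|\le C|\Upsilon|$. Let $\chi$ be the product of $\sqrt{t-t_0}$ with a cutoff function on the ball, and let $m=\max\chi|\Upsilon|$ over a compact time interval starting at $t_0$. Absorbing the gradient terms into the two squares, we get
$$(\partial_t-\Delta)(\chi^2|\Upsilon|^2)\le C(1+m)|\Upsilon|^2.$$
So $\chi^2|\Upsilon|^2+C'(1+m)\operatorname{tr}\mathbf G$ is a subsolution for large $C'$. The maximum principle gives $m^2\le C(1+m)$, and hence $m\le C$.

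On a smaller cylinder, each entry of $\mathbf G$ now solves a uniformly parabolic equation with bounded right-hand side. The Krylov–Safonov estimate makes $\mathbf G$ Hölder continuous, and $g$ as well by (4.2). The $L^p$ and Schauder estimates then bound all derivatives. In particular, the flow extends past every finite time.

Finally, $u_i(p)$ and $f$ are locally bounded on $M_\sigma$ by Proposition 3.3, and $\Box$ applied to them is constant. The Schauder estimates give the last assertion. ∎

## 5. Convergence of the flow

In this section we identify the limit and complete the proof of the Main Theorem.

Let $Y$ be the variation field of a family of solutions of $\Box p=-v$ with fixed $e_i,\ell_i$. In an adapted frame, $Y=(0,Y_y,Y_f)$ with $(Y_y)_a=\rho_a\mathcal S$ and $Y_f=\mathcal S$. Hence $\langle Y,p_a\rangle=\rho_a\mathcal S$, and
$$G(Y^\perp,Y^\perp)=h^{ab}\langle Y,p_a\rangle\langle Y,p_b\rangle+|Y_f|^2$$
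is smooth on $M$. By Lemma 2.3(b), its maximum over $M$ is nonincreasing in time.

**Lemma 5.1.** *Every sequence $t_j\to\infty$ has a subsequence along which $p(\cdot,t_j)$ converges smoothly to a potential $p_\infty$ with $\mathcal Lp_\infty=v$.*

*Proof.* By Proposition 4.2, a subsequence of $p(\cdot,t_j+t)$ converges to a solution $p_\infty$ defined for all $t\in\mathbb R$. It has the same $e_i,\ell_i$.

Take $Y=\partial_tp$ and $J=Y^\perp$. The maximum of $G(J,J)$ is monotone along the original flow, so it is constant along $p_\infty$. By the strong maximum principle on $M$ and Lemma 2.3(b), the vector $J$ of the limit flow is independent of $x$ at each time.

Since $J$ is normal everywhere, $\langle J,p_\infty\rangle$ is independent of $x$. It follows that $\langle J,e_i\rangle=0$ for all $i$, and so $\langle J,v\rangle=0$. Therefore
$$\langle J,J\rangle=\langle J,\mathcal Lp_\infty-v\rangle=0.$$
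The normal spaces are negative definite, so $J=0$. Thus $Y$ is tangent and has zero $x$-component, and $Y=0$. ∎

*Proof of Main Theorem.* The converse part is contained in Proposition 2.2. Assume that (0.1) has a positive solution. By Proposition 4.2 the flow exists for all time. By Lemma 5.1 and Proposition 2.2, some sequence $p(\cdot,t_j)$ converges to the potential $p_\infty$ of a steady soliton with the same matrix.

To see that the whole flow converges, let $p^s$ be the solution with initial value
$$(1-s)p_\infty+s\,p(\cdot,t_j),\qquad0\le s\le1.$$
For large $j$ these initial values are potentials with the same $e_i,\ell_i$, and they lie in a fixed compact family. So the estimates of Sections 3 and 4 hold uniformly in $s$ and $j$.

The solutions depend smoothly on $s$. Put $Y=\partial_sp^s$ and $J=Y^\perp$. Initially $G(J,J)\le\delta_j^2$, where $\delta_j\to0$, and this bound persists for all time. The vector $Y$ is the projection of $J$ to $\{x=0\}$ along the tangent plane. By Proposition 4.1, $|Y|\le C\delta_j$ on each compact subset of $\mathbb R^d$.

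Integrating in $s$, we get $|p(\cdot,t)-p_\infty|\le C\delta_j$ on that subset for all $t\ge t_j$. So $p_\infty$ is the only limit, and the convergence is smooth on $M$ by Proposition 4.2.

By Lemma 3.1, $v$ is the only vector in $W_0$ with $\langle v,e_i\rangle=-\frac12$ for all $i$. Proposition 2.2 therefore shows that the limit is Bismut–Hermitian–Einstein exactly when $\bar v=\sum v_j\xi_j$ vanishes. ∎

## 6. Examples

In this section we construct initial metrics with prescribed vectors $e_i$ and prove the Corollary.

**Lemma 6.1.** *Suppose that the fan of $M$ is the normal fan of a polytope. Let $e_i=(\xi_i,*,\phi_i)\in W$ satisfy $\langle e_i,e_j\rangle=0$ whenever $i$ and $j$ lie in a common cone, including $i=j$. Then $M$ has a pluriclosed metric of real type with these $e_i$.*

*Proof.* Let $\kappa_\sigma:\mathbb R^d\to W$ be linear, with $\kappa_\sigma(\xi_i)=e_i$ for $i\in\sigma$. Its image is isotropic, so there is an adapted frame in which $\kappa_\sigma(x)=(x,0,0)$.

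Take an invariant partition of unity $\chi_\sigma$ subordinate to the cover $M_\sigma$, and put $F^0=\sum\chi_\sigma\kappa_\sigma$. On $M_\tau$, the difference $\kappa_\sigma-\kappa_\tau$ depends only on the $x_j$ with $j\notin\sigma$, and $\chi_\sigma$ vanishes near these $D_j$. So $F^0-\kappa_\tau$ is smooth on $M_\tau$. Moreover $\langle e_i,F^0\rangle=0$ near $D_i$. Hence the form $h^0$ induced by $F^0$ is smooth in each chart, though not necessarily positive.

Write the polytope as $\{l_i\ge0\}$, with $l_i=\mathrm{const}-\xi_i\cdot y$. Let $U(x)$ be the Legendre transform of $\sum l_i\log l_i$. By Guillemin's computation [Gu], in adapted coordinates $\partial_iU=\mathrm{const}+\rho_i\mathcal S$, and $U_{ab}\,dw_a\,d\bar w_b$ is a smooth positive form in $z$. That computation takes place in a single chart and does not use rationality of the $\xi_i$.

For large $C$, the map $F^0+(0,C\nabla U,0)$ induces the positive form $h^0+2C\nabla^2U$. It is the required potential. ∎

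*Proof of Corollary.* Take $d=2$, $k=n-2$, $N=2n-2$ and $\vartheta=2\pi/N$. For $s\in\mathbb Z/N$ with $s\ne\pm1$, choose $\lambda_s=\lambda_{-s}>0$ such that
$$\sum\lambda_s=1,\qquad\sum\lambda_s\cos s\vartheta=\cos\vartheta.$$
This is possible because $1>\cos\vartheta>\cos s\vartheta$ for $s\ne0,\pm1$.

The circulant matrix $\sum_s\lambda_s\cos(s(i-j)\vartheta)$ is nonnegative of rank $N-2$. So it is the Gram matrix of vectors $\phi_1,\dots,\phi_N\in\mathbb R^{N-2}=\mathbb C^k$. Put
$$\xi_j=(\cos j\vartheta,\sin j\vartheta),\qquad e_j=(\xi_j,\tfrac12\xi_j,\phi_j).$$
Then
$$\langle e_i,e_j\rangle=\cos((i-j)\vartheta)-\sum_s\lambda_s\cos(s(i-j)\vartheta),$$
which vanishes for $j=i$ and $j=i\pm1$. The Gram matrix of the vectors $(\xi_j,\phi_j)$ has every Fourier mode positive, so the corresponding $\nu_j$ form a basis of $\mathfrak k$. The vector
$$v=\frac1{2N\lambda_0}\sum_je_j$$
satisfies $\langle v,e_i\rangle=-\frac12$ and $\bar v=0$.

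Now insert between $e_1$ and $e_2$ the $r$ vectors
$$e_1+\frac j{r+1}(e_2-e_1),\qquad1\le j\le r.$$
Consecutive vectors still span isotropic planes, and each new vector has product $-\frac12$ with $v$. The sum of the new vectors is $\frac r2(e_1+e_2)$, so $v$ is a positive combination of all $N+r$ vectors. Thus (0.1) has a positive solution with $\bar v=0$.

Let $\Lambda$ be generated by all the corresponding $\nu$'s. It has the basis
$$\nu_1,\quad\frac{\nu_2-\nu_1}{r+1},\quad\nu_3,\dots,\nu_N,$$
and each consecutive pair of $\nu$'s is part of a basis. These data define a manifold $M$ of dimension $n$. Every complete fan in the plane is the normal fan of a polygon. So Lemma 6.1 and the Main Theorem give a Bismut–Hermitian–Einstein metric on $M$.

Since the $\nu$'s generate $\Lambda=\pi_1(M^\circ)$, the manifold $M$ is simply connected. For the same reason $H_2(M^\circ)\to H_2(M)$ is zero: a two-torus having a circle $\nu_i$ as a factor bounds in $M$. The exact sequence of the pair $(M,M^\circ)$ gives
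$$H_2(M,\mathbb Z)=\ker(\mathbb Z^{N+r}\to\Lambda)=\mathbb Z^r.$$
Hence $H^2(M,\mathbb Z)$ is torsion free, and $\mathrm{Ric}^B=0$ implies $c_1(M)=0$. A simply connected compact Kähler manifold with $c_1=0$ has no nonzero holomorphic vector field, so $M$ is not Kähler.

By Oh's theorem [Oh], a closed simply connected spin six-manifold with an effective $T^4$-action and $b_2=r$ is diffeomorphic to $r(S^2\times S^4)\#(r+1)(S^3\times S^3)$. This settles the case $n=3$.

Let $r\ge1$. A compact simply connected Bismut-flat manifold is a Lie group [WYZ], and so has $b_2=0$. Thus $M$ has no Bismut-flat metric.

Suppose that $M=M_1\times M_2$ with both factors of positive dimension. The components along $M_1$ and $M_2$ of the fields in $\mathbb C^n$ commute with $\mathbb C^n$, hence belong to $\mathbb C^n$. So $M^\circ$ is a product of open orbits. Neither factor is a torus, so each contributes an invariant divisor, and divisors coming from different factors meet. This is impossible, because the $D_i$ form a cycle of length $N+r\ge5$. ∎

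**Remark 6.2.** The positivity in (0.1) is a real restriction. In the construction above take $r=0$ and $N\ge6$, and replace each $e_j$ by $t_je_j$ with $t_j>0$. The original matrix $A$ is invertible and has exactly two negative eigenvalues. The new system (0.1) has a positive solution exactly when $A^{-1}(t_j^{-1})_j$ is a positive vector.

If this held for all $t$, then $A$ and $A^{-1}$ would both have nonnegative entries, and $A$ would be a monomial matrix. Being symmetric with zero diagonal, it would have $N/2$ negative eigenvalues, which is a contradiction. So for some $t$ the system is solvable, but no soliton of real type has that matrix. For generic $t$ near $(1,\dots,1)$, the Main Theorem gives solitons which are not Bismut–Hermitian–Einstein.
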